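\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{mathptmx}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\poly}{\mathrm{poly}}

\title{\bf An improved bound on the approximability of job shop scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study makespan minimization in job shops with $n$ jobs and $m$ machines, where a job may return to a machine any number of times. When preemption is allowed, or all operations have unit length, we give a randomized polynomial-time algorithm with approximation ratio $O(\log^*\min(n,m))$. The best published ratio was $O(\log m/\log\log m)$.

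\smallskip
We also show that an absolute constant ratio is achievable in time $2^{\poly(\min(n,m))}$ times a polynomial in the input size. For non-preemptive job shops with $N$ operations we obtain the ratio $O(\log N\cdot\log^*\min(n,m))$.

\smallskip
Whether the preemptive problem has a constant-factor approximation in polynomial time is still open.
\end{abstract}

\section{Introduction}

A \emph{job shop} consists of $m$ machines and $n$ jobs. Each job is a sequence of operations that must be carried out in order, and each operation needs a specified machine for a specified length of time. A machine works on one operation at a time. We wish to minimize the \emph{makespan}, the time at which the last job finishes. In the \emph{preemptive} problem an operation may be interrupted and resumed later. Up to constant factors this is the same as the problem with unit-length operations, in which a job is just a word over the alphabet $[m]=\{1,\dots,m\}$.

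There are two obvious lower bounds on the makespan: the \emph{congestion} $C$, which is the largest total load of a machine, and the \emph{dilation} $D$, which is the length of the longest job. Leighton, Maggs and Rao~\cite{LMR} proved that makespan $O(C+D)$ is attainable if operations have unit length and no job visits a machine twice. Feige and Scheideler~\cite{FS} allowed arbitrary lengths, at most $p_{\max}$, and obtained preemptive schedules of makespan $O(C+D\log\log p_{\max})$, again for jobs that never revisit a machine.

Less is known when revisits are allowed. Shmoys, Stein and Wein~\cite{SSW} gave the first polylogarithmic approximation, and Goldberg, Paterson, Srinivasan and Sweedyk~\cite{GPSS} improved it. For the preemptive problem, Bansal, Kimbrel and Sviridenko~\cite{BKS} obtained the ratio $O(\log m/\log\log m)$, as well as $2+\varepsilon$ for each fixed $m$. On the other side, ratios below $5/4$ are NP-hard for unit operations~\cite{WHH}. Whether a ratio independent of $m$ is possible is a long-standing question; see \cite{SW,MS}.

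Without preemption a constant ratio is ruled out unless $\mathrm P=\mathrm{NP}$~\cite{MS}. Recently Ma, Hu, Chen, Lin and Zhang~\cite{MHCLZ} determined the best deterministic ratio for the special case of flow shops to be $\Theta(\log m)$. For general job shops, the guarantee of \cite{GPSS}, written in terms of the total number $N$ of operations, is $O((\log N/\log\log N)^2)$.

\subsection{Our results}

We give informal statements here. The precise versions are Theorems~\ref{thm:main}, \ref{thm:fpt} and~\ref{thm:nonpreemptive}. Our main result does not reach a constant ratio, but it comes within a single factor of the iterated logarithm.

\begin{theorem}[Informal]
The preemptive job shop problem, and the job shop problem with unit operations, can be approximated within a factor $O(\log^*\min(n,m))$ in randomized polynomial time.
\end{theorem}

The second result removes the remaining factor at the price of fixed-parameter running time. Its constant is worse than that of \cite{BKS}, but the degree of the polynomial does not depend on $m$, and the number of operations per job is unrestricted.

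\begin{theorem}[Informal]
Both problems can be approximated within an absolute constant factor in randomized time $2^{\poly(\min(n,m))}$ times a polynomial in the input size.
\end{theorem}

Finally, we save almost a full logarithm in the non-preemptive problem.

\begin{theorem}[Informal]
The non-preemptive job shop problem can be approximated within a factor $O(\log N\cdot\log^*\min(n,m))$ in randomized polynomial time.
\end{theorem}

\subsection{Our techniques}

The algorithms of \cite{SSW,GPSS} delay each job at random and then stretch time to resolve collisions, so every job pays for the worst collision. We instead slow down only the jobs that meet a crowded machine. The difficulty is that such slowdowns destroy the independence of the delays. To cope with it, we give every machine a randomly changing \emph{price}, which determines how slowly jobs pass through it. Prices are updated so that the joint law of prices and positions is explicit at every moment. As a result, all but a sparse random set of jobs finish in time $O(C+D)$. The explicit law is modelled on product-form queueing networks~\cite{Kelly} and their integral representations~\cite{MM}. The idea of running a process with prescribed one-time marginals is familiar from mimicking theorems~\cite{Gyongy}.

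The unfinished set is sparse only on average, and it contains dense clusters. We gather these clusters into \emph{groups}, schedule each small group by itself, and then move it as one rigid unit through the same random process. Different groups interact weakly, and so the failure probability drops by an exponential in each round. After $O(\log^* n)$ rounds almost nothing remains. This use of a random phase that leaves small clusters goes back to Beck~\cite{Beck}. We count clusters with weights exponential in their size, as in the cluster expansion of Koteck\'y and Preiss~\cite{KP}.

If groups were scheduled recursively, the losses of the rounds would multiply. They only add up because we compare with the optimum rather than with $C+D$. A group is a sub-instance, so its optimum is at most that of the whole instance, and we approximate it within a constant. Exact dynamic programming is too slow for this, since groups have unbounded size and jobs are long. However, the letter frequencies of a word can oscillate noticeably at only a few scales. This is the principle behind the regularity lemma for words of Axenovich, Person and Puzynina~\cite{APP}. We find a scale at which the words of the group hardly oscillate, search exhaustively above that scale, and use the random process below it.

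\section{Preliminaries}

An instance has $n$ jobs, $m$ machines and $N$ operations, with positive rational lengths. Every machine is used, so $n,m\le N$. We use the following notation.
\begin{itemize}
\item $\OPT$ is the optimal \emph{preemptive} makespan, and $L=\max(C,D)\le\OPT$. Schedules are preemptive unless we say otherwise. Deleting jobs does not increase $\OPT$.
\item In a \emph{unit instance} all lengths equal $1$. We then view jobs as words over $[m]$.
\item A schedule of a unit instance is \emph{integral} if every operation occupies a \emph{slot} $[t-1,t]$ with $t$ a positive integer.
\item $\log^* x$ is the least $r\ge1$ such that $r$ applications of $\log_2$ take $x$ to a number at most $1$.
\end{itemize}

\noindent{\bf Reduction to unit instances.}
As in \cite{SSW}, round every length up to a multiple of $L/N$, and cut the operations into pieces of length $L/N$. This produces at most $nN+N$ pieces. It adds at most $L$ work in total, and the added work can be done while everything else is suspended. So the optimum at most doubles, and it suffices to treat unit instances.

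The next lemma turns a schedule of a unit instance into an integral one that is at most three times as long.

\begin{lemma}\label{lem:slots}
Suppose that in some schedule each operation $e$ starts at time $a_e$ and finishes at time $b_e$, and let $u>0$. In polynomial time we can assign to each operation $e$ of length $u$ an interval $[zu,(z+1)u]\subseteq[3a_e,3b_e]$ with $z\in\mathbb Z$, so that operations on the same machine get different intervals.
\end{lemma}
\begin{proof}
Rescale so that $u=1$, and fix a machine. The slots allowed for $e$ form a nonempty run of consecutive slots. Consider the operations whose runs lie within $h\ge1$ given consecutive slots. Their intervals $[3a_e,3b_e]$ lie in one interval of length $h+2$. The machine therefore processed all of them within time $(h+2)/3\le h$, so there are at most $h$ of them. This is Hall's condition for intervals, and the required matching exists.
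\end{proof}

We also need the rounding theorem of Karp, Leighton, Rivest, Thompson, Vazirani and Vazirani.

\begin{lemma}[\cite{KLRTVV}]\label{lem:round}
Let $A$ be a real matrix such that in each column the positive entries sum to at most $1$ and the negative entries sum to at least $-1$. For every real vector $y$, one can round each coordinate of $y$ up or down to get an integer vector $\hat y$ with $(A\hat y)_r<(Ay)_r+1$ for every row $r$.
\end{lemma}

\section{Scheduling all but a sparse set of jobs}

We state the result of this section for objects that may use several machines at once, because it will be applied to groups of jobs.

A \emph{convoy} of length $T$ and width $k$ is a sequence $S(1),\dots,S(T)$ of subsets of $[m]$, each of size at most $k$. For real $x$, put $S(x)=S(\lceil x\rceil)$ if $0<x\le T$, and $S(x)=\emptyset$ otherwise. Given convoys $S_1,\dots,S_n$, let $c_{ji}$ be the number of $t\in[T]$ with $i\in S_j(t)$. Their \emph{load} is $\max_i\sum_jc_{ji}$.

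A \emph{pacing} consists of nondecreasing, piecewise linear, $1$-Lipschitz functions $x_j\colon[0,4T]\to\mathbb R$, one for each convoy. Convoy $j$ \emph{fails} if $x_j(0)>0$ or $x_j(4T)<T$. The work of machine $i$ in the $t$'th unit of time is
\[
W_{it}=\sum_j\bigl|\{x\in[x_j(t-1),x_j(t)]:i\in S_j(x)\}\bigr|,
\]
where $|\cdot|$ denotes length. The \emph{cost} of the pacing is $\sum_{t=1}^{4T}(1+\max_iW_{it})$.

\begin{theorem}\label{thm:pacing}
Given $n$ convoys of length $T$, width $k$ and load at most $B$, where $B>0$, one can sample in expected time $\poly(n,m,k,T)$ a pacing of expected cost at most $40T$ such that, for every set $Q$ of convoys,
\[
\Pr[\text{all convoys in }Q\text{ fail}]\le\bigl(5e^{-T/(8kB)}\bigr)^{|Q|}.
\]
\end{theorem}

If the load is zero, we take $x_j(t)=t$. Otherwise we may assume that $B$ equals the load, and so is a positive integer.

\subsection{The construction}

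Set
\[
b=kB,\qquad\gamma=\frac b{b+1},\qquad\eta=\frac1{8k^2},\qquad M=16m^3n^2.
\]
A \emph{price vector} is an element $\xi\in\{0,1,\dots,n\}^m$. Let $\mu$ be the distribution on price vectors with $\mu(\xi)$ proportional to $\eta^{\xi_1+\dots+\xi_m}$. Let $h$ be the probability density on $\mathbb R$ with $h(u)$ proportional to $\gamma^{|\lfloor u\rfloor|}$. Define
\[
d_j(x,\xi)=1+k\sum_{i\in S_j(x)}\xi_i,\qquad\theta_j(x,\xi)=\int_0^xd_j(y,\xi)\,dy.
\]
Under prices $\xi$, convoy $j$ will move at speed $1/d_j$. For each $\xi$, the function $\theta_j(\cdot,\xi)$ is an increasing bijection of $\mathbb R$.

A \emph{state} is a pair $(x,\xi)$ with $x\in\mathbb R^n$. We will ensure that the state at time $t$ has density
\begin{equation}\label{eq:law}
\pi_t(x,\xi)=\mu(\xi)\prod_{j=1}^nd_j(x_j,\xi)\,h(u_j),\qquad\text{where }u_j=t-T-\theta_j(x_j,\xi).
\end{equation}
By a change of variables, this says that $\xi,u_1,\dots,u_n$ are independent, $\xi$ has law $\mu$, and each $u_j$ has density $h$.

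Let $e_i$ be the $i$'th unit vector. At the current time $t$, if $\xi_i<n$, put
\[
R_i(x,\xi)=\frac{\pi_t(x,\xi+e_i)}{\pi_t(x,\xi)},\qquad r_i(x,\xi)=\min\bigl(R_i(x,\xi),n\bigr).
\]
If $\xi_i=n$, put $r_i(x,\xi)=0$.

We draw the initial state from $\pi_0$ and perform $4TM$ \emph{ticks}, each of duration $1/M$. A tick has two steps.
\begin{enumerate}
\item {[Motion]} Keeping $\xi$ fixed, move each convoy $j$ at speed $1/d_j(x_j,\xi)$ for time $1/M$.
\item {[Price update]} Keeping $x$ fixed, choose a machine $i$ and a sign uniformly at random. If the sign is $+$, increase $\xi_i$ by one with probability $r_i(x,\xi)/n$. If the sign is $-$ and $\xi_i>0$, replace $\xi$ by $\xi'=\xi-e_i$ with probability $r_i(x,\xi')/(nR_i(x,\xi'))$, which is at most $1/n$.
\end{enumerate}
The trajectories $x_j$ form a pacing.

\subsection{Analysis of the construction}

\begin{lemma}\label{lem:law}
At each time $t$ that is a multiple of $1/M$, the state has density $\pi_t$.
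\end{lemma}
\begin{proof}
The motion adds $1/M$ both to $t$ and to every $\theta_j(x_j,\xi)$. It thus leaves $\xi$ and all the $u_j$ unchanged, and carries $\pi_t$ to $\pi_{t+1/M}$. The price update satisfies detailed balance for the current density, since the probabilities of the transitions $\xi\to\xi+e_i$ and $\xi+e_i\to\xi$ have ratio $R_i(x,\xi)$.
\end{proof}

In the state $(x,\xi)$, machine $i$ works at rate
\[
\ell_i(x,\xi)=\sum_{j:\,i\in S_j(x_j)}\frac1{d_j(x_j,\xi)}.
\]
The next lemma shows that a high rate pushes the price up, whatever the state.

\begin{lemma}\label{lem:drift}
In every state, $\ell_i\le7+r_i$.
\end{lemma}
\begin{proof}
If $\xi_i=n$, then $\ell_i\le n/(1+kn)<1$. So assume that $\xi_i<n$ and $\ell_i>7$. We examine how the three kinds of factors in \eqref{eq:law} change when $\xi_i$ increases by one.

The factor $\mu(\xi)$ is multiplied by $\eta$. Each $u_j$ changes by at most the integer $kc_{ji}$, and hence so does $\lfloor u_j\rfloor$. Thus $\prod_jh(u_j)$ is multiplied by at least $\gamma^{kB}\ge1/e$. Finally, if $i\in S_j(x_j)$, then $d_j$ is multiplied by $1+k/d_j\ge(1+k)^{1/d_j}$, and otherwise $d_j$ is unchanged. Therefore
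\[
R_i\ge\frac{(1+k)^{\ell_i}}{8ek^2}\ge\frac{2^{\ell_i-2}}{8e}\ge2^{\ell_i-7}\ge\ell_i-7.
\]
Since also $\ell_i\le n$, the lemma follows.
\end{proof}

Prices are bounded, so they cannot be pushed up for long. This bounds the work without any estimate of a mixing time.

\begin{lemma}\label{lem:work}
For every $t\in[4T]$ we have $\E\max_iW_{it}\le9$.
\end{lemma}
\begin{proof}
Consider the $M$ ticks between times $t-1$ and $t$. Let $\bar\ell_i$ be the average of $\ell_i$ over the $M$ states that immediately precede the price updates. By Lemma~\ref{lem:drift}, the conditional expected change of $\xi_i$ in one update is at least
\[
\frac{r_i-1}{2mn}\ge\frac{\ell_i-8}{2mn}.
\]
Let $Z_i$ be the total change of $\xi_i$ minus the sum of these conditional expected changes. It is a sum of $M$ martingale differences of variance at most $1$, so $\E Z_i^2\le M$ and $\E\max_i|Z_i|\le\sqrt{mM}$. The total change of $\xi_i$ is at most $n$, and hence
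\[
\bar\ell_i\le8+\frac{2mn}M\bigl(n+|Z_i|\bigr).
\]
By the choice of $M$, this gives $\E\max_i\bar\ell_i\le8+\frac18+\frac12$.

Suppose that the closed interval traversed by $x_j$ in a tick contains no integer. Then the contribution of convoy $j$ to $W_{it}$ in that tick equals its contribution to $\bar\ell_i$. The function $x_j$ is strictly increasing and gains at most $1$ over all $M$ ticks, so at most four ticks are not of this kind. Thus $W_{it}\le\bar\ell_i+4n/M\le\bar\ell_i+\frac14$.
\end{proof}

\begin{lemma}\label{lem:fail}
For every set $Q$, the probability that all convoys in $Q$ fail is at most $(5e^{-T/(8b)})^{|Q|}$.
\end{lemma}
\begin{proof}
Let $\lambda=1/(4b)$. We may assume $5e^{-\lambda T}\le1$, as otherwise the claim is trivial. Note that $\frac12\le\gamma\le e^{-2\lambda}$. If $u$ has density $h$, then $\Pr[|u|\ge y]\le2\gamma^{y-1}\le4e^{-2\lambda y}$, and so $\E e^{\lambda|u|}\le5$.

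Call convoy $j$ \emph{early} if $x_j(0)>0$. This means that $u_j<-T$ at time $0$. By independence, all convoys of a set $P$ are early with probability at most $(5e^{-\lambda T})^{|P|}$.

Call convoy $j$ \emph{late} if $x_j(4T)<T$. This means that $u_j+\theta_j(T,\xi)>3T$ at time $4T$. We have
\[
\lambda\sum_{j\in P}\theta_j(T,\xi)=\lambda T|P|+\sum_iy_i\xi_i,\qquad\text{where }y_i=\lambda k\sum_{j\in P}c_{ji}.
\]
Here $0\le y_i\le\frac14$ and $\sum_iy_i\le\lambda k^2T|P|$. Under $\mu$ the $\xi_i$ are independent truncated geometric variables, and
\[
\E e^{y_i\xi_i}\le\frac{1-\eta}{1-\eta e^{y_i}}\le e^{2\eta y_i}.
\]
Hence $\E\exp(\sum_iy_i\xi_i)\le e^{\lambda T|P|/4}$. By Lemma~\ref{lem:law} and Markov's inequality, all convoys of $P$ are late with probability at most
\[
5^{|P|}e^{\lambda T|P|(1+1/4-3)}\le(5e^{-\lambda T})^{|P|}.
\]

If all of $Q$ fails, then $Q$ splits into an early part and a late part. There are $2^{|Q|}$ splittings, and in each of them one part has size at least $|Q|/2$. The probability is therefore at most $(2\sqrt5\,e^{-\lambda T/2})^{|Q|}$, and $2\sqrt5<5$.
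\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pacing}]
In view of Lemmas~\ref{lem:work} and~\ref{lem:fail}, only the running time needs comment. There are polynomially many ticks. The only real numbers involved are the fractional parts of the initial $u_j$, which are uniform in $[0,1)$. Given the discrete history of the process, $x_j$ and $u_j$ are nonconstant affine functions of the $j$'th fractional part, with rational coefficients of expected polynomial size. The process needs only the integer parts of such functions, and given these, all transition probabilities are rationals of polynomial size.

We can therefore simulate the process exactly, revealing the bits of the fractional parts on demand. Each comparison uses $O(1)$ new bits in expectation. At the end we fix rational values consistent with all comparisons. This changes neither the set of failed convoys nor the upper bound on $W_{it}$ used in Lemma~\ref{lem:work}.
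\end{proof}

\subsection{From pacings to schedules}

\begin{lemma}\label{lem:convert}
Let $G_1,G_2,\dots$ be disjoint sets of jobs of a unit instance, each with its own integral schedule of makespan at most $T$. Suppose that some operations are declared \emph{exempt}, and that on each machine all exempt operations belong to a single $G_j$. Let $S_j(t)$ be the set of machines on which the schedule of $G_j$ runs a non-exempt operation in slot $t$. From a pacing of these convoys of cost $K$, one obtains a schedule of makespan at most $2K$ for the union of the $G_j$ whose convoys do not fail.
\end{lemma}
\begin{proof}
Discard the failed sets. For $t=1,\dots,4T$ in turn, we carry out the part $[x_j(t-1),x_j(t)]$ of the schedule of every remaining $G_j$. This part overlaps at most two slots. We use two phases, one for the portions lying in the earlier slots and one for those in the later slots. Within a phase each job has at most one operation, so every machine can process its portions consecutively in any order. Machine $i$ receives at most $W_{it}$ non-exempt work and at most $1$ exempt work. So each phase takes time at most $1+\max_iW_{it}$.
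\end{proof}

\begin{corollary}\label{cor:most}
Fix $p\in(0,1)$. Given a unit instance, one can sample in expected polynomial time a set $F$ of jobs and a schedule of the jobs outside $F$, such that the expected makespan is $O_p(L)$ and $\Pr[Q\subseteq F]\le p^{|Q|}$ for every set $Q$.
\end{corollary}
\begin{proof}
Treat each job as a convoy of width $1$, padded with empty sets to length $T=\lceil8L\ln(5/p)\rceil$. Apply Theorem~\ref{thm:pacing} with $B=L$, and then Lemma~\ref{lem:convert}.
\end{proof}

Following \cite{BKS}, we handle short jobs separately. This allows us to replace $n$ by $m$ in our bounds.

\begin{lemma}\label{lem:short}
In a unit instance, at most $m^2$ jobs are longer than $L/m$. The remaining jobs can be scheduled in expected polynomial time with expected makespan $O(L)$.
\end{lemma}
\begin{proof}
The total work is at most $mL$, which gives the first claim. Put $d=L/m$. Apply Corollary~\ref{cor:most} with $p=1/8$ to the short jobs, then to those left unscheduled, and so on, $\lceil\log_2m\rceil$ times. The expected work left is at most $L$, and we perform it one operation at a time.

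Let $C_r$ be the congestion left after $r$ applications, and condition on the jobs that remain. If they place loads $y_jd$ on some machine, then $y_j\in[0,1]$. Expanding the product, we get
\[
\E\exp\Bigl(\sum_{j\in F}y_j\Bigr)=\E\prod_j\bigl(1+\mathbf 1_{j\in F}(e^{y_j}-1)\bigr)\le\prod_j(1+2py_j)\le e^{C_r/(4d)}.
\]
Summing over machines and using Jensen's inequality gives $\E C_{r+1}\le\E C_r/4+d\ln m$. Thus $\E C_r\le4^{-r}L+2d\ln m$. The next application costs $O(\E C_r+d)$ in expectation, so the total is $O(L+d(1+\log m)^2)=O(L)$.
\end{proof}

\section{A constant ratio for few jobs}

\begin{theorem}\label{thm:few}
For a unit instance with $k$ jobs, one can find a schedule of expected makespan $O(\OPT)$ in expected time $2^{O(k^6)}\poly(N)$. The implied constants are absolute.
\end{theorem}

We may assume $k\ge2$. Put $J=k^4$ and $s=\lfloor\log_kD\rfloor$. If $s\le J+1$, we find an optimal integral schedule by breadth-first search over the at most $(D+1)^k=2^{O(k^6)}$ vectors recording the progress of each job. Its makespan is at most $3\,\OPT$ by Lemma~\ref{lem:slots}. From now on assume $s>J+1$.

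\subsection{Choosing a scale}

Let $w_r=k^{s-1-r}$ for $0\le r\le J$. Shorten every word so that its length is a multiple of $w_0$. Since $w_0\le D/k$, the removed \emph{tails} have total length at most $D$. For a word $\beta$, let $f_\beta\in\mathbb R^m$ be its vector of letter frequencies, whose entries sum to $1$.

For a given $r<J$, we cut the words into \emph{blocks} of length $w_r$, and each block into $k$ \emph{sub-blocks} of length $w_{r+1}$. A block $\beta$ is \emph{good} if $\|f_\sigma-f_\beta\|_\infty\le1/k$ for each of its sub-blocks $\sigma$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:scale}
For some $r<J$, the bad blocks have total length at most $D$.
\end{lemma}
\begin{proof}
Let $\Phi_r=\sum_\beta w_r\|f_\beta\|_2^2$, where $\beta$ runs over the pieces of length $w_r$. Then $0\le\Phi_r\le kD$. As $f_\beta$ is the average of the $f_\sigma$ over its sub-blocks,
\[
\Phi_{r+1}-\Phi_r=\sum_\beta\sum_{\sigma\subseteq\beta}w_{r+1}\|f_\sigma-f_\beta\|_2^2.
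\]
For some $r<J$ this is at most $kD/J=D/k^3$. Each bad block contributes at least $w_{r+1}/k^2=w_r/k^3$.
\end{proof}

Fix such an $r$ and write $w=w_r$. Each job has at most $k^{J+1}$ blocks.

\subsection{Planning and executing the blocks}

A \emph{stage} is a set of good blocks, at most one from each job, such that $\sum_\beta f_\beta(i)\le5$ for every machine $i$. A \emph{plan} is a sequence of stages that contains each good block once, with the blocks of each job in their proper order.

\begin{lemma}\label{lem:plan}
There is a plan with at most $8\,\OPT/w$ stages.
\end{lemma}
\begin{proof}
Take an integral schedule of makespan at most $3\,\OPT$. Cut time into windows of length $w$. Since $w\le\OPT$, there are at most $4\,\OPT/w$ windows. For a good block $\beta$, let $y_{\beta t}$ be the fraction of its letters processed in window $t$. Then $\sum_ty_{\beta t}=1$. We claim that
\begin{equation}\label{eq:frac}
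\sum_\beta y_{\beta t}f_\beta(i)\le4\qquad\text{for all }i\text{ and }t.
\end{equation}
To see this, give each letter of a good block $\beta$ the weight $f_\beta(i)$. The left side of \eqref{eq:frac}, multiplied by $w$, is the weight processed in window $t$. The letters of one job in that window are consecutive, so they form whole sub-blocks together with at most $2w/k$ other letters. Over all jobs, these other letters weigh at most $2w$. A whole sub-block $\sigma$ of a good block weighs at most $|\sigma|f_\sigma(i)+|\sigma|/k$. The first terms count operations run on machine $i$ in the window, and so sum to at most $w$. The second terms sum to at most $w$ as well, since the window contains at most $kw$ letters. This proves \eqref{eq:frac}.

Now apply Lemma~\ref{lem:round}. The column $(\beta,t)$ has the entry $f_\beta(i)$ in row $(i,t)$ for each $i$, and the entry $-1$ in a row indexed by $\beta$. We get $\hat y_{\beta t}\in\{0,1\}$ with $\sum_t\hat y_{\beta t}>0$ and $\sum_\beta\hat y_{\beta t}f_\beta(i)<5$. Assign each good block to one window with $\hat y_{\beta t}=1$. For that window $y_{\beta t}>0$, so the assigned windows are nondecreasing along each job. A window meets at most two blocks of a job. Hence the blocks assigned to it can be split into two stages that respect the order.
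\end{proof}

\begin{lemma}\label{lem:stage}
The blocks of a stage can be scheduled in expected polynomial time with expected makespan $O(w)$.
\end{lemma}
\begin{proof}
We make repeated \emph{attempts}. In an attempt, each unfinished block offers its next sub-block. We apply Corollary~\ref{cor:most} with $p=1/16$ to the offered sub-blocks, and those in $F$ are offered again in the next attempt.

Because the blocks are good, the offered sub-blocks have congestion at most $(w/k)(5+k\cdot\frac1k)=6w/k$, however far the various blocks have progressed. So each attempt has conditional expected makespan $O(w/k)$.

A block that is unfinished after $a\ge2k$ attempts has failed in at least $a/2$ of them. This has probability at most $2^a16^{-a/2}=2^{-a}$. The expected number of attempts is thus at most $2k+\sum_{a\ge2k}k2^{-a}\le2k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Find a shortest plan by breadth-first search, where a vertex records how many good blocks of each job are done. There are at most $(k^{J+1}+1)^k=2^{O(k^6)}$ vertices, each with at most $2^k$ successors. Execute the stages in order using Lemma~\ref{lem:stage}. By Lemma~\ref{lem:plan} this takes expected time $O(\OPT)$ on the machines. Run each bad block and each tail alone, between stages, once it is next in its job. This adds at most $2D$.
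\end{proof}

\section{The algorithm for many jobs}

We now reduce a unit instance to sub-instances with few jobs. The reduction calls an \emph{auxiliary procedure}, which takes a set of jobs and returns an integral schedule for it. The procedure may be randomized. We assume that it leaves no slot entirely empty, so that its makespan is at most $N$.

\begin{theorem}\label{thm:reduction}
There is a randomized algorithm for unit instances that works in $R=O(\log^*n)$ rounds. In round $r$ it calls the auxiliary procedure on disjoint sets of at most $k_r$ jobs, where $k_R=O(\log^2n)$ and $k_r=O((\log\log n)^2)$ for $r<R$. Apart from these calls it runs in expected polynomial time. Its expected makespan is
\[
O\Bigl(L+\sum_{r=1}^R\E T_r\Bigr),
\]
where $T_r$ is the maximum of $L$ and the makespans returned in round $r$.
\end{theorem}

The unscheduled jobs will be kept in a family $\G$ of disjoint nonempty sets, called \emph{groups}. We say that a random family $\G$ is \emph{$(a,p)$-sparse} if there is a deterministic function $\omega\ge0$ on nonempty sets of jobs such that
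\begin{align}
\Pr[G_1,\dots,G_t\in\G]&\le\omega(G_1)\cdots\omega(G_t)&&\text{for all pairwise disjoint }G_1,\dots,G_t,\label{eq:sparse1}\\
\sum_{G\ni j}\omega(G)e^{a|G|}&\le p&&\text{for every job }j.\label{eq:sparse2}
\end{align}
The property is preserved when $a$ decreases or $p$ increases.

\subsection{Merging groups}

Let $k\ge16$ be a power of two. Call a set of jobs \emph{small} if it has at most $k$ elements, and \emph{large} otherwise. All the notions that follow refer to the original instance, and so are not random.

Let $c_{ji}$ be the number of operations of job $j$ on machine $i$. These operations are \emph{heavy} if $c_{ji}>L/k^{10}$, and \emph{light} otherwise. Two jobs are \emph{neighbors} if they have heavy operations on a common machine. A job is heavy on at most $k^{10}$ machines, and at most $k^{10}$ jobs are heavy on a machine. So each job has at most $k^{20}$ neighbors.

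We sort the light operations by the size of $c_{ji}$. For each integer $q$ with $2^q\ge k^{10}$, let
\[
E_{iq}=\{j:2^{-q-1}L<c_{ji}\le2^{-q}L\},\qquad t_{iq}=\bigl\lceil2^{q/2}+|E_{iq}|/k^5\bigr\rceil.
\]
For each $q$, a job lies in at most $2^{q+1}$ of the sets $E_{iq}$. For each $i$, we have $\sum_q|E_{iq}|2^{-q}\le2$.

The merging procedure has two steps.
\begin{enumerate}
\item {[Light merges]} While some $E_{iq}$ meets at least $t_{iq}$ small groups, replace exactly $t_{iq}$ of these groups by their union.
\item {[Heavy merges]} While two small groups have heavy operations on a common machine, replace them by their union.
\end{enumerate}

\begin{lemma}\label{lem:load}
After merging, on each machine at most one small group has heavy operations, and the small groups together have at most $6L/k^4$ light operations.
\end{lemma}
\begin{proof}
The first claim is the stopping condition of Step~2. After Step~1, fewer than $t_{iq}$ small groups meet $E_{iq}$, and Step~2 cannot increase that number. Each such group has at most $k$ jobs. So the small groups have at most
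\[
\sum_{2^q\ge k^{10}}\Bigl(2^{q/2}+\frac{|E_{iq}|}{k^5}\Bigr)k\,2^{-q}L\le kL\Bigl(\frac4{k^5}+\frac2{k^5}\Bigr)
\]
light operations on machine $i$.
\end{proof}

\begin{lemma}\label{lem:merge}
If $\G$ is $(a,k^{-30})$-sparse, then the merged family $\G'$ is $(a,3k^{-30})$-sparse.
\end{lemma}
\begin{proof}
Let $p=k^{-30}$, let $\omega$ witness the sparsity of $\G$, and put $z(G)=\omega(G)e^{a|G|}$.

Since $t_{iq}\ge k^5>k$, a light merge creates a large group, which is never merged again. Hence each $G\in\G'$ has a partition into members of $\G$ of one of the following two types.
\begin{itemize}
\item[(A)] For some $i$ and $q$, there are exactly $t_{iq}$ parts, each of them small and meeting $E_{iq}$.
\item[(B)] Either there is just one part, or $|G|\le2k$ and the parts form a connected graph, in which two parts are adjacent if they contain a pair of neighbors.
\end{itemize}
For any set $G$, let $\omega'(G)$ be the sum of $\prod_{H\in\mathcal P}\omega(H)$ over its partitions $\mathcal P$ of these types. By the union bound, \eqref{eq:sparse1} holds for $\G'$ and $\omega'$. To verify \eqref{eq:sparse2}, fix a job $j$. We must sum $\prod_{H\in\mathcal P}z(H)$ over all such partitions of all sets containing $j$.

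A partition of type (B) can be listed starting with the part containing $j$, so that each later part contains a neighbor of a job in an earlier part. The sum of $z$ over the first part is at most $p$. Each later part must contain one of at most $2k\cdot k^{20}$ jobs determined by the earlier parts, and so contributes a factor of at most $2k^{21}p\le\frac12$. Type (B) therefore contributes at most $2p$.

For type (A), the part containing $j$ again contributes at most $p$. It is small, so for each $q$ it meets at most $k2^{q+1}$ sets $E_{iq}$. Fix one such set $E$, and let $v=t_{iq}-1$. Then $v\ge|E|/k^5$ and $v\ge2^{q/2}-1$. The other parts form an unordered collection of $v$ distinct sets meeting $E$. They contribute at most
\[
\frac{(|E|p)^v}{v!}\le\Bigl(\frac{e|E|p}v\Bigr)^v\le(ek^5p)^v\le2^{-v}\le2^{1-2^{q/2}}.
\]
So type (A) contributes at most $p\sum_qk\,2^{q+2-2^{q/2}}$. In this sum $q\ge40$ and $k\le2^{q/10}$, so the contribution is less than $p$.
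\end{proof}

\subsection{One round}

A round with parameter $k$ proceeds as follows.
\begin{enumerate}
\item Merge the groups as above.
\item Call the auxiliary procedure on each small group. Let $T$ be the maximum of $L$ and the makespans returned.
\item Declare the heavy operations of small groups exempt, and form the convoys of Lemma~\ref{lem:convert}. They have length $T$ and width $k$. By Lemma~\ref{lem:load}, the exemptions are permitted and the load is at most $B=6L/k^4$.
\item Sample a pacing using Theorem~\ref{thm:pacing}. Schedule the small groups whose convoys do not fail, and remove them from the family.
\end{enumerate}
By Theorem~\ref{thm:pacing} and Lemma~\ref{lem:convert}, the round adds at most $80\,\E T$ to the expected makespan.

\begin{lemma}\label{lem:oneround}
If the family is $(2/\sqrt k,\,k^{-30})$-sparse before the round, then it is $(1/\sqrt k,\,e^{-\sqrt k})$-sparse after it.
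\end{lemma}
\begin{proof}
Let $\G'$ and $\omega'$ be as in Lemma~\ref{lem:merge}. Condition on $\G'$ and on the schedules returned in Step~2. We have $T/(8kB)\ge k^3/48$, and $5e^{-k^3/48}\le e^{-\sqrt k}$ because $k\ge16$. So any $t$ given small groups all remain with conditional probability at most $e^{-t\sqrt k}$.

Define $\omega''(G)=e^{-\sqrt k}\omega'(G)$ for small $G$, and $\omega''(G)=\omega'(G)$ for large $G$. Then \eqref{eq:sparse1} holds for the new family and $\omega''$. Moreover,
\[
\omega''(G)\,e^{|G|/\sqrt k}\le e^{-\sqrt k}\,\omega'(G)\,e^{2|G|/\sqrt k}
\]
for every $G$. For small $G$ this follows from the definition, and for large $G$ it follows from $|G|/\sqrt k>\sqrt k$. Summing over $G\ni j$ gives at most $3k^{-30}e^{-\sqrt k}\le e^{-\sqrt k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $g(k)$ be the least power of two that is at least $(30\ln k)^2$. Fix a constant $k_0\ge16$ such that $g(k)\le k/4$ for all $k>k_0$. Start with the least power of two that is at least $\max(n,16)$, and apply $g$ repeatedly until the value is at most $k_0$. List the values in increasing order as $k_1<\dots<k_{R+1}$. All of them are at least $16$. We have $R=O(\log^*n)$, and the $k_r$ obey the stated bounds. For $r\le R$,
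\begin{equation}\label{eq:params}
e^{-\sqrt{k_r}}\le k_{r+1}^{-30}\qquad\text{and}\qquad2/\sqrt{k_{r+1}}\le1/\sqrt{k_r}.
\end{equation}

First apply Corollary~\ref{cor:most} with the constant $p=k_0^{-30}/2$, at expected cost $O(L)$. Make each job of $F$ a group by itself. Since $e^{2/\sqrt{k_1}}<2$, this family is $(2/\sqrt{k_1},k_1^{-30})$-sparse.

Next perform rounds with parameters $k_1,\dots,k_R$, placing their schedules one after another. By Lemma~\ref{lem:oneround} and \eqref{eq:params}, the family after round $r$ is $(2/\sqrt{k_{r+1}},k_{r+1}^{-30})$-sparse. At the end, each job is therefore unscheduled with probability at most $k_{R+1}^{-30}\le1/n$. We run the remaining jobs one at a time, which adds at most $D$ in expectation.
\end{proof}

\subsection{Proofs of the main results}

\begin{theorem}[Preemptive job shops]\label{thm:main}
There is a randomized algorithm that, in expected polynomial time, finds for any job shop a preemptive schedule of expected makespan $O(\log^*\min(n,m))\cdot\OPT$. For unit instances the schedule can be made integral.
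\end{theorem}
\begin{proof}
By Section~2 and Lemma~\ref{lem:short}, it is enough to achieve the ratio $O(\log^*n)$ on unit instances.

Any algorithm with expected ratio $\rho\ge1$ gives an auxiliary procedure as follows. Run it $N$ times on the given set, keep the best schedule, make it integral by Lemma~\ref{lem:slots}, and delete empty slots. The optimum of the set is at most $\OPT$. So by Markov's inequality, the result exceeds $6\rho\,\OPT$ with probability at most $2^{-N}$. It never exceeds $N$, and a round makes at most $N$ calls. Hence
\[
\E T_r\le6\rho\,\OPT+N^22^{-N}=O(\rho\,\OPT).
\]

Let $\mathcal A$ be the algorithm of Theorem~\ref{thm:reduction} with Theorem~\ref{thm:few} used in every round. It has ratio $O(\log^*n)$ and expected running time $2^{O(\log^{12}n)}\poly(N)$.

Only the last round of $\mathcal A$ is too slow. Our final algorithm again follows Theorem~\ref{thm:reduction}. It uses Theorem~\ref{thm:few} in the rounds $r<R$, and it uses $\mathcal A$ in round $R$, where the sets have $O(\log^2n)$ jobs. Every call now takes expected time $2^{O((\log\log n)^{12})}\poly(N)$, which is polynomial. Each of the first $R-1$ rounds contributes $O(\OPT)$ to the expected makespan, and the last contributes $O(\log^*n)\cdot\OPT$.
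\end{proof}

\begin{theorem}[Few jobs or few machines]\label{thm:fpt}
For any job shop, a preemptive schedule of expected makespan $O(\OPT)$ can be found in expected time $2^{O(\min(n,m^2)^6)}$ times a polynomial in the input size. For unit instances the schedule can be made integral.
\end{theorem}
\begin{proof}
Pass to a unit instance. Schedule the short jobs by Lemma~\ref{lem:short}, and the at most $\min(n,m^2)$ others by Theorem~\ref{thm:few}. Lemma~\ref{lem:slots} gives integrality.
\end{proof}

To remove preemptions we align operations to dyadic intervals and then serialize the intervals, as in Goldberg et al.~\cite{GPSS}.

\begin{theorem}[Non-preemptive job shops]\label{thm:nonpreemptive}
For any job shop with $N\ge2$ operations, one can find in expected polynomial time a non-preemptive schedule of expected makespan $O(\log N\cdot\log^*\min(n,m))\cdot\OPT$.
\end{theorem}
\begin{proof}
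Round each length up to the nearest number of the form $2^aL/N$ with $a\ge0$ an integer. At most $\lceil\log_2N\rceil+1$ lengths occur, and the preemptive optimum is now at most $2\,\OPT+L$. Use Theorem~\ref{thm:main} to find a preemptive schedule of the rounded instance, and let $S$ be its makespan.

Apply Lemma~\ref{lem:slots} separately for each length. Every operation receives an aligned subinterval of $[0,3S]$ of its own length. Operations that receive the same interval use different machines. The intervals of one job have disjoint interiors and appear in the order of its operations.

Sort the intervals that were used by their left endpoints, breaking ties arbitrarily. For each interval in turn, run all its operations simultaneously. This is a feasible non-preemptive schedule. The intervals of any one length take total time at most $3S$, so the makespan is at most $3S(\lceil\log_2N\rceil+1)$.
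\end{proof}

\section{Concluding remarks}

We have not settled whether the preemptive job shop has a constant-factor approximation in polynomial time. Our loss comes from running the rounds one after another. Running them at the same time would require a wide convoy to share machines with the many narrow convoys of earlier rounds, whereas Theorem~\ref{thm:pacing} is useful only when the product of width and load is small compared to the length. It seems that one would need to let the members of a large group be delayed individually, without losing the schedule computed for the group.

We also do not know whether every job shop has a preemptive schedule of makespan $O(C+D)$. The proof of Theorem~\ref{thm:few} competes with the optimum without estimating it, so our guarantees are relative to $\OPT$ and not to $C+D$.

Finally, it would be good to have a deterministic algorithm. The analysis of Theorem~\ref{thm:pacing} describes the state at each single time, but says nothing about the final state given the initial one. For this reason the method of conditional expectations does not apply directly.

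\end{document}
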